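\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\arabic*$^\circ$.}

\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\hP}{\mathcal{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
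\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\hocolim}{hocolim}
\DeclareMathOperator{\modu}{mod}
\renewcommand{\Im}{\operatorname{Im}}

\title[Quiver normal forms for stability conditions]{Quiver normal forms for stability conditions\\ on local Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda$ be a non-commutative crepant resolution of a complete Gorenstein threefold singularity, not necessarily isolated, and let $\D$ be its finite length derived category. We prove that every Bridgeland stability condition on $\D$ is assembled from King's stability for $\Lambda$. The circle of phases splits into finitely many arcs, and on each open arc a single auto-equivalence identifies the semistable objects with King semistable modules. For a generic stability condition this holds at the endpoints too, so all of its semistable objects are parametrized by moduli spaces of representations of one fixed quiver with relations. The result applies to all McKay quivers in dimension three, consistent dimer models and local del Pezzo surfaces, and to every component of the stability space.

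The normal form is compatible with Frobenius morphisms. As applications, $\D$ has no numerical stability condition, and the Gepner equation has solutions only for integral parameters.

\vskip .3cm
{\parindent=0pt \it Key words:} Stability condition; Calabi-Yau category; Non-commutative crepant resolution; Frobenius morphism; Gepner equation
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A stability condition in the sense of Bridgeland \cite{B1} is easy to understand when its heart is a module category, since it then reduces to the stability of King \cite{Ki}. For the Ginzburg algebra of a Dynkin quiver, such hearts fill the principal component of the stability space. Chang-Qiu \cite{CQ} used this fact to fold that component by a Frobenius morphism, and to study numerical and Gepner type stability conditions.

We consider the Calabi-Yau-3 algebras that come from geometry, namely the non-commutative crepant resolutions $\Lambda$ of Gorenstein threefold singularities. Let $\D$ be the finite length derived category of $\Lambda$ and $\A$ its standard heart. Finite length hearts no longer suffice here. Near the large volume limit of the local projective plane, for instance, the phases of stable objects are dense. We show that the quiver nevertheless controls all of $\Stab\D$.

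Let $\sigma=(Z,\hP)$ be any point of $\Stab\D$. In Proposition~\ref{pp:point} we prove that the class $\delta$ of a point has non-zero central charge, and that its phase has a canonical lift $\phi_\delta\in\mathbb{R}$. Our main result, Theorem~\ref{thm:normal}, says that whenever $|c-\phi_\delta|<1$ there is an auto-equivalence $\Phi$ with
\[
    \Phi(\A)\subset\hP(c-1,c+1].
\]
In other words, up to an auto-equivalence, every heart of $\sigma$ is a single tilt of $\A$. Theorem~\ref{thm:king} deduces that, for all but finitely many phases $\psi$ modulo $1$, the slice $\hP(\psi)$ is a category of King semistable $\Lambda$-modules. Up to shifts, only finitely many auto-equivalences are needed, and no phase is excluded if $\sigma$ is generic. The algebra $\Lambda$ stays fixed throughout. In particular, semistable objects of bounded mass have bounded length (Corollary~\ref{cor:moduli}).

We then treat the three themes of \cite{CQ} in this setting. Theorem~\ref{thm:F} shows that the normal form of a Frobenius stable condition can be chosen equivariantly, so that folding stability conditions reduces to folding modules. Theorem~\ref{thm:numerical} shows that no numerical stability condition exists. Theorem~\ref{thm:Gepner} shows that every Gepner point is a fixed point of an auto-equivalence.

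The proof has two steps. We first extend a Noetherian t-structure from $\D$ to all perfect complexes, and show that the extension is standard over the smooth locus of the singularity. We then modify $\Lambda$, first along the singular curves and then at the closed point, until it becomes a tilting complex in good position with respect to $\sigma$. The first step is modelled on the adic formalism of Deligne and Ekedahl \cite{E}, and uses Noetherian hearts in the spirit of Abramovich-Polishchuk \cite{AP}. The second adapts Amiot's fundamental domain for cluster categories \cite{A,IY} to an arbitrary t-structure. It also resembles the minimal extension of perverse coherent sheaves \cite{AB}.

The closest earlier results concern particular components or particular singularities. Bridgeland \cite{B2} and Bayer-Macr\`i \cite{BM} described a distinguished component for the local projective plane, and Hirano-Wemyss \cite{HW} did so for flops. Quiver descriptions of Bridgeland moduli spaces on $\mathbb{P}^2$ appear in \cite{ABCH}. The algebras $\Lambda$ attached to del Pezzo surfaces are studied in \cite{BS,NV}. Stability spaces of Calabi-Yau threefolds can be disconnected \cite{N}, so a statement about all components cannot in general be reached by wall-crossing from one of them. For K3 surfaces, arbitrary components were recently treated by Ouchi \cite{O}, by a different method.

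We do not prove that $\Phi$ is a product of spherical twists, and we do not decide whether $\Stab\D$ is connected for a local del Pezzo surface.

\subsection*{Notations and conventions}
Let $(R,\m)$ be a complete local normal Gorenstein domain of dimension $3$, with arbitrary residue field. Modules are right modules. We use the following notations.
\begin{itemize}
\item $U=\Spec R\setminus\{\m\}$, and $V\subset U$ is its regular locus. The complement of $V$ in $\Spec R$ has dimension at most $1$.
\item $\T=\D^b(\modu\Lambda)$, and $\D\subset\T$ consists of the complexes with finite length cohomology.
\item $\T_\p$, $\D_\p$: the corresponding categories for $\Lambda_\p$, where $\p\in\Spec R$.
\item $\A$: the category of finite length $\Lambda$-modules.
\item $H^i$: ordinary cohomology. $\h^i$: cohomology for another t-structure.
\item $X^*=\RHom_\Lambda(X,\Lambda)$, and $X^\vee$ is the Matlis dual of $X$.
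\item $X/f$: the cone of multiplication by $f\in R$ on $X$.
\item $\mathcal{X}*\mathcal{Y}$: the objects $E$ admitting a triangle $X\to E\to Y$ with $X\in\mathcal{X}$ and $Y\in\mathcal{Y}$.
\end{itemize}

\section{Preliminaries}

\subsection{Non-commutative crepant resolutions}
Following \cite{V}, we assume that $\Lambda=\End_R(M)$ for a non-zero reflexive module $M$, that $\Lambda$ is Cohen-Macaulay over $R$, and that it has finite global dimension. Then all objects of $\T$ are perfect, and $\Lambda^{\op}$ satisfies the same assumptions. For $\p\in V$ the module $M_\p$ is free, so $\Lambda_\p$ is a matrix algebra over $R_\p$.

\begin{example}
Over $\mathbb{C}$, the following algebras are of this kind after completion: the skew group algebra of any finite subgroup of $\mathrm{SL}_3$; the Jacobian algebra of a geometrically consistent dimer model \cite{Br}; and the algebra of a geometric helix on a del Pezzo surface \cite{V,BS}. In these cases $\D$ is also the derived category of coherent sheaves on a projective crepant resolution, supported on the fibre over $\m$.
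\end{example}

The order $\Lambda$ is symmetric \cite[Section 2]{IR}, so $X^*\cong\RHom_R(X,R)$. Let $\p$ have height $d$, and let $X\in\T_\p$ and $E\in\D_\p$. Local duality and adjunction give
\begin{equation}\label{eq:dual}
    E^*[d]\cong E^\vee,\qquad
    \Hom(X,E)^\vee\cong\Hom(X^*,E^\vee)\cong\Hom(E,X[d]),
\end{equation}
where Matlis duals are taken over $R_\p$.

Suppose that $Y\in\T$ has one-dimensional support, and that $f\in\m$ satisfies $Y/f\in\D$. Put $Y^\dagger=Y^*[2]$. By \eqref{eq:dual},
\begin{equation}\label{eq:dagger}
    Y^\dagger/f\cong(Y/f)^\vee,\qquad (Y^\dagger)_\p\cong(Y_\p)^\vee\quad\text{for $\p$ of height $2$}.
\end{equation}

\subsection{Koszul complexes}
Fix a prime $\p$ and a bounded t-structure on $\D_\p$. Choose generators $x_1,\dots,x_r$ of $\p$, and let $K_n$ be the Koszul complex on $x_1^n,\dots,x_r^n$, placed in degrees $-r,\dots,0$. Define
\[
    \T_\p^{\le n}=\{X\in\T_\p\mid\Hom(X,\D_\p^{\ge n+1})=0\}.
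\]
We drop the index when $\p=\m$.

\begin{lemma}\label{lem:nak}
Let $X,L\in\T_\p$ and $f\in\p$.
\begin{enumerate}
\item $X\in\T_\p^{\le n}$ if and only if $X/f\in\T_\p^{\le n}$. Hence, for each $j\geq1$, this is equivalent to $X\otimes K_j\in\D_\p^{\le n}$.
\item If $\Hom(L,\D_\p^{\le n})=0$, then $\Hom(L,\T_\p^{\le n})=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The class $\T_\p^{\le n}$ is closed under cones. Conversely, if $\Hom(X/f,E)=0$ for some $E\in\D_\p$, then $f$ is injective on the finite length module $\Hom(X,E)$, which must vanish. This gives $1^\circ$.

For $2^\circ$, let $X\in\T_\p^{\le n}$. The complex $\RHom(L,X)\otimes K_1=\RHom(L,X\otimes K_1)$ has no cohomology in degrees $\ge0$. By Nakayama's lemma applied to the top cohomology, neither has $\RHom(L,X)$.
\end{proof}

\subsection{The class of a point}
The group $K(\D)$ is free on the finitely many simple modules. Let $\chi$ be the Euler pairing, computed with lengths over $R$. Define the non-zero class $\delta\in K(\D)_{\mathbb{Q}}$ by requiring $\chi(e\Lambda,\delta)=\rank(eM)$ for all idempotents $e$.

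Let $\q\in V$ have height $2$, let $f\in\m\setminus\q$, and let $Y\in\T$ be supported on the closure of $\q$. Then
\begin{equation}\label{eq:delta}
    [Y/f]=\len\big(R/(\q,f)\big)\cdot\sum_i(-1)^i\len_{\Lambda_\q}H^i(Y)_\q\cdot\delta .
\end{equation}
To see this, pair both sides with $e\Lambda$ and apply the associativity formula for multiplicities to the $R$-modules $H^i(Y)e$. If $S$ is the simple $\Lambda_\q$-module, then $Se$ has length $\rank(eM)$ over $R_\q$, and the formula follows.

\subsection{Stability conditions}
Let $\Stab\D$ be the space of stability conditions $\sigma=(Z,\hP)$ having the support property with respect to $K(\D)$. The map $\sigma\mapsto Z$ is a local homeomorphism to $\Hom(K(\D),\mathbb{C})$, see \cite{B1,Ba}.

Call $\sigma$ \emph{rational} if $Z$ takes values in $\mathbb{Q}(\mathrm{i})$. Such $\sigma$ are dense. A \emph{rational cut} is a real number $\phi$ with $e^{\mathrm{i}\pi\phi}\in\mathbb{R}\cdot\mathbb{Q}(\mathrm{i})$. For rational $\sigma$ and a rational cut $\phi$, the images of $Z$ and of $\Im(e^{-\mathrm{i}\pi\phi}Z)$ are discrete. The heart $\hP(\phi,\phi+1]$ is then Noetherian by \cite[Proposition 5.0.1]{AP}.

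Call $\sigma$ \emph{generic} if $Z(u),Z(v)$ are independent over $\mathbb{R}$ whenever $u,v\in K(\D)$ are independent. This holds outside countably many real hypersurfaces.

Matlis duality gives a stability condition $\sigma^\vee$ for $\Lambda^{\op}$, with $\hP^\vee(\phi)=\hP(-\phi)^\vee$ and $Z^\vee(E^\vee)=\overline{Z(E)}$.

\subsection{Tilting and King stability}
If a heart $\h$ lies in $\A*\A[-1]$, then $\A\subset\h[1]*\h$, and conversely. In this case $\A$ has a torsion pair with torsion class $\A\cap\h[1]$ and torsion free class $\A\cap\h$. Moreover, $\h=(\A\cap\h)*(\A[-1]\cap\h)$, see \cite[Lemma 1.1.2]{P}.

For $\theta\colon K(\D)\to\mathbb{R}$, let $\W_\theta\subset\A$ be the category of \emph{$\theta$-semistable} modules. These are the modules $N$ with $\theta(N)=0$ and $\theta(N')\le0$ for all $N'\subset N$.

\begin{lemma}\label{lem:king}
Suppose that $\A\subset\hP(c-1,c+1]$. Put $\theta=\Im(e^{-\mathrm{i}\pi c}Z)$ and $\A_j=\A\cap\hP(c+j)$. Then
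\[
    \W_\theta=\A_1*\A_0,\qquad \hP(c)=\A_0*\A_1[-1].
\]
\begin{enumerate}
\item If $\A\subset\hP(c-1,c+1)$, then $\hP(c)=\W_\theta$, and $\sigma$ is determined by $c$ and $Z$.
\item If $\sigma$ is generic, then $\hP(c)$ equals $\W_\theta$ or $\W_\theta[-1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
On the torsion class $\A\cap\hP(c,c+1]$ we have $\theta\ge0$, with equality exactly on $\A_1$. On the torsion free class $\A\cap\hP(c-1,c]$ we have $\theta\le0$, with equality exactly on $\A_0$. These classes are closed under quotients and submodules respectively, so $\A_0$ and $\A_1$ lie in $\W_\theta$. Conversely, $\theta$ vanishes on the torsion part and on the torsion free part of any module in $\W_\theta$. This proves the first equality. For the second, write an object of $\hP(c)$ as an extension of a shifted torsion module by a torsion free module. Both terms have $\theta\le0$, hence $\theta=0$.

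In case $1^\circ$ we have $\A_1=0$. The torsion class consists of the modules whose non-zero quotients all have $\theta>0$. Thus $\theta$ determines the heart $\hP(c-1,c]$. In case $2^\circ$, non-zero modules in $\A_0$ and $\A_1$ would have negatively proportional classes. So one of these two categories is zero.
\end{proof}

\section{Extending t-structures}
In this section, $\h$ is the heart of a bounded t-structure on $\D$, and we assume that $\h$ is Noetherian. The ring $R$ acts on $\h$, and every object is killed by a power of $\m$. Since $\A$ has finitely many simples, there is an integer $b$ with $\A\subset\D^{\le b}\cap\D^{\ge -b}$. Consequently all objects of $\h$ have ordinary cohomology in degrees $[-b,b]$.

An \emph{adic system} is a sequence $(N_n)_{n\ge0}$ in $\h$ with identifications $N_n=N_{n+1}/\m^nN_{n+1}$. Let $x_1,\dots,x_r$ generate $\m$. Multiplication by $x_i$ on $N_{n+1}$ factors through a map $N_n\to N_{n+1}$. These maps induce commuting operators $t_1,\dots,t_r$ of degree one on the graded object $G$ with $G_n=\m^nN_{n+1}$, and $G$ is a quotient of $N_1[t_1,\dots,t_r]$. The proof of the Hilbert basis theorem shows that $G$ is Noetherian, that is, its $t$-stable graded subobjects satisfy the ascending chain condition.

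\begin{lemma}\label{lem:fg}
For an adic system, each $\varprojlim_n H^j(N_n)$ is a finitely generated $R$-module.
\end{lemma}
\begin{proof}
We first claim that $H^j(G)=\bigoplus_nH^j(G_n)$ is finitely generated over $R[t_1,\dots,t_r]$, for every Noetherian graded object $G$ in degrees $\ge0$. This is clear for $r=0$. In general, the kernel and the cokernel of $t_r$ on $G$ are Noetherian over $r-1$ variables. By induction and the long exact sequences, $H^j(G)/t_rH^j(G)$ is finitely generated. The graded Nakayama lemma proves the claim.

Let $L=\varprojlim H^j(N_n)$ and $L^n=\ker(L\to H^j(N_n))$. This is a separated filtration with $\m L^n\subset L^{n+1}$. Moreover, $L^n/L^{n+1}$ embeds into the image of $H^j(G_n)\to H^j(N_{n+1})$, compatibly with the $t_i$. So the associated graded module of $L$ is a subquotient of $H^j(G)$, and is finitely generated. As $R$ is complete, lifts of its generators generate $L$.
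\end{proof}

\begin{proposition}\label{pp:extend}
The class $\T^{\le0}$ is the aisle of a bounded t-structure on $\T$. This t-structure extends the given one on $\D$, and its heart $\widehat\h$ is Noetherian.
\end{proposition}
\begin{proof}
Let $X\in\T^{\le0}$, and put $N_n=\h^0(X\otimes K_n)/\m^n\h^0(X\otimes K_n)$. This object represents $\Hom(X,-)$ on the objects of $\h$ killed by $\m^n$. Hence $(N_n)$ is an adic system, equipped with compatible maps $X\to N_n$. For $E\in\h$, consider
\begin{equation}\label{eq:colim}
    \varinjlim_n\Hom(N_n,E[j])\longrightarrow\Hom(X,E[j]).
\end{equation}
This map is bijective for $j\le0$. It is also injective for $j=1$. Indeed, suppose that an extension $E'$ of $N_n$ by $E$ becomes trivial over $X$. Then $X\to N_n$ lifts to $E'$, and the lift factors through some $N_{n'}$. The extension therefore splits over $N_{n'}$.

Let $Y=(\hocolim N_n^\vee)^\vee$, which is a homotopy limit of the $N_n$. Its cohomology modules are $\varprojlim H^j(N_n)$, so $Y\in\T$ by Lemma~\ref{lem:fg}. Matlis duality then gives $Y^\vee\cong\hocolim N_n^\vee$. For $E\in\D$ the complex $E^\vee$ is perfect, so
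\[
    \Hom(Y,E)=\Hom(E^\vee,Y^\vee)=\varinjlim_n\Hom(N_n,E).
\]
The maps $X\to N_n$ lift to a map $X\to Y$. By the properties of \eqref{eq:colim}, its fibre $X'$ lies in $\T^{\le-1}$. The Milnor sequence gives $\Hom(\T^{\le-1},Y)=0$.

By Lemma~\ref{lem:nak}, every object of $\T$ lies in some $\T^{\le n}$. Iterating the construction therefore yields all truncation triangles, and we obtain a t-structure extending the given one. Objects of $\T^{\le-n}$ have no ordinary cohomology above degree $b-n$, by Lemma~\ref{lem:nak} and Nakayama's lemma. So they have no non-zero maps to a fixed object when $n\gg0$. This proves boundedness.

If $X\in\widehat\h$, then $X'=0$, so \eqref{eq:colim} is bijective for all $j$. A chain of epimorphisms $X_1\to X_2\to\cdots$ in $\widehat\h$ induces epimorphisms of the adic systems and of their graded objects. The latter chain stabilizes, hence so does the former. For large $i$, the cone of $X_i\to X_{i+1}$ thus has no non-zero maps to $\D$, and it vanishes.
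\end{proof}

The localization $\T\to\T_\p$ is essentially surjective, and it localizes the $\Hom$ modules. So $\T_\p$ inherits a bounded t-structure for which localization is t-exact. As truncations are $R$-linear, this t-structure restricts to $\D_\p$. Note that $\T^{\le n}$ localizes into $\T_\p^{\le n}$.

We will use the following construction twice. For $G\in\widehat\h$ and $f\in R$, the kernels of the powers of $f$ on $G$ stabilize. Let $G_{[f]}$ be the quotient by the stable kernel. It agrees with $G$ wherever $f$ is invertible. Since $f$ is a monomorphism on $G_{[f]}$, we have $G_{[f]}/f\in\widehat\h$.

\begin{proposition}\label{pp:standard}
There is an integer $a=a(\h)$ with the following properties.
\begin{enumerate}
\item For $\p\in V$, the heart of $\D_\p$ consists of the objects $N[a]$, where $N$ is a finite length $\Lambda_\p$-module.
\item $\h^i(\Lambda)$ vanishes over $V$ for all $i>a$.
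\item Let $\q\in V$ have height $2$, and let $f\in\m\setminus\q$. There is an object $Y\in\T$, supported on the closure of $\q$, such that $Y/f\in\h$ and $Y_\q[-a]$ is a non-zero module.
\end{enumerate}
\end{proposition}
\begin{proof}
For $\p\in V$, the algebra $\Lambda_\p$ has one simple module. Take non-zero objects $E,E'$ in the heart of $\D_\p$. Let $t$ be the top ordinary degree of $E$, and $s$ the bottom one of $E'$. A non-zero map $H^t(E)\to H^s(E')$ exists, and it gives a non-zero map $E\to E'[s-t]$. Hence $s\ge t$. So the whole heart is concentrated in one degree $-a(\p)$.

Now let $\q\in V$, let $\p\supset\q$ be a prime whose height is larger by one, and let $f\in\p\setminus\q$. Put
\[
    Y=\h^{a(\q)}(\Lambda/\q\Lambda)_{[f]} .
\]
This object is killed by $\q$, and $Y_\q$ is a non-zero module placed in degree $-a(\q)$. Also, $(Y/f)_\p$ lies in the heart of $\D_\p$. If $\p\in V$, it follows that $(Y/f)_\p$ is concentrated in degree $-a(\p)$. By Nakayama's lemma the same holds for $Y_\p$, and hence $a(\q)=a(\p)$. Every prime in $V$ is joined to the zero ideal by such steps, which proves $1^\circ$. The case $\p=\m$ gives $3^\circ$.

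Finally, let $i$ be maximal such that $\h^i(\Lambda)$ is non-zero over $V$, and let $\p\in V$ be minimal in its support. Then $\h^i(\Lambda)_\p=N[a]$ by $1^\circ$. The truncation map $\Lambda_\p\to N[a-i]$ is non-zero, so $i=a$.
\end{proof}

\section{The phase of a point}
In this section, we let the cut vary and record where the integer $a$ changes.

\begin{definition}
A number $\phi$ is a \emph{lower bound} for $\sigma$ if there is a morphism $L\to\Lambda$ in $\T$, invertible over $V$, such that $\Hom(L,\hP(\le\phi))=0$. Let $\phi_\delta(\sigma)$ be the supremum of the lower bounds.
\end{definition}

\begin{proposition}\label{pp:point}
The function $\phi_\delta$ is finite and continuous on $\Stab\D$. For every $\sigma$,
\[
    Z(\delta)\in\mathbb{R}_{>0}\cdot e^{\mathrm{i}\pi\phi_\delta(\sigma)}
    \qquad\text{and}\qquad
    \phi_\delta(\sigma^\vee)\ge-\phi_\delta(\sigma).
\]
\end{proposition}
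\begin{proof}
First let $\sigma$ be rational. For a rational cut $\phi$, put $a(\phi)=a(\hP(\phi,\phi+1])$, so that $a(\phi+1)=a(\phi)+1$. If $a(\phi)\le0$, then $L=\tau_{\le0}\Lambda$ shows that $\phi$ is a lower bound, by Proposition~\ref{pp:standard}. Conversely, if $\phi$ is a lower bound, then localizing $L$ at the zero ideal gives $a(\phi)\le0$. Hence $\phi_\delta$ is finite, and $a(\phi)=0$ for all rational cuts $\phi\in(\phi_\delta-1,\phi_\delta)$.

For such a cut, take $Y$, $\q$ and $f$ as in Proposition~\ref{pp:standard}. By \eqref{eq:delta}, the class of $Y/f\in\hP(\phi,\phi+1]$ is a positive multiple of $\delta$. So $Z(\delta)$ lies in the half plane of phases $(\phi,\phi+1]$. As $\phi$ varies, these half planes intersect in the ray of phase $\phi_\delta$.

By \eqref{eq:dagger}, we have $Y^\dagger/f\in\hP^\vee[-\phi-1,-\phi)$. Let $\phi'<-\phi-1$ be a rational cut. By Lemma~\ref{lem:nak}, the object $Y^\dagger$ lies in the aisle extending $\hP^\vee(>\phi')$. But $(Y^\dagger)_\q$ is a non-zero module of finite length. So the integer $a$ for this aisle is at most $0$, and $\phi'$ is a lower bound for $\sigma^\vee$. Letting $\phi$ tend to $\phi_\delta-1$, we get $\phi_\delta(\sigma^\vee)\ge-\phi_\delta(\sigma)$.

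If two slicings have distance less than $\epsilon$, then their values of $\phi_\delta$ differ by at most $\epsilon$. By density, $\phi_\delta$ is finite and continuous everywhere, the inequality holds everywhere, and $Z(\delta)\in\mathbb{R}_{\ge0}\cdot e^{\mathrm{i}\pi\phi_\delta}$. Finally, $Z(\delta)$ is one of a system of local coordinates. Near a zero of it, there would be a loop along which it winds once around the origin. This is impossible, since $\pi\phi_\delta$ is a continuous branch of its argument.
\end{proof}

\section{The normal form}
In this section, we construct the auto-equivalence $\Phi$. The same lemma is applied twice, in dimension two and in dimension three.

\subsection{Adapted objects}
Let $\p$ have height $d\in\{2,3\}$, and let $U_\p$ be the punctured spectrum of $R_\p$. Fix any bounded t-structure on $\D_\p$. Call $L\in\T_\p$ \emph{adapted} if
\[
    \Hom(L,\D_\p^{\ge1})=0\quad\text{and}\quad\Hom(L,\D_\p^{\le1-d})=0 .
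\]
By \eqref{eq:dual}, the second condition is equivalent to $\Hom(\D_\p^{\le1},L)=0$.

\begin{lemma}\label{lem:adapted}
\leavevmode
\begin{enumerate}
\item Let $L^-\to L^+$ be a morphism with cone $C\in\D_\p$. Suppose that $L^-$ satisfies the first condition and $L^+$ the second. Then the fibre $L$ of $L^+\to\tau_{\ge1}C$ is adapted.
\item Let $L,L'$ be adapted. Then $\Hom(L,L'[i])=0$ for $i\ge d-1$. The restriction
\[
    \Hom(L,L'[i])\longrightarrow H^i\big(U_\p,\RHom(L,L')\big)
\]
is bijective for $i\le0$ and injective for $i=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are triangles $L^-\to L\to\tau_{\le0}C$ and $(\tau_{\ge1}C)[-1]\to L\to L^+$. The first gives $\Hom(L,\D_\p^{\ge1})=0$, and the second gives $\Hom(\D_\p^{\le1},L)=0$. This proves $1^\circ$.

The vanishing in $2^\circ$ follows from Lemma~\ref{lem:nak}, because $L'[i]\in\T_\p^{\le-i}$. Local cohomology is given by
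\[
    H^i_\p\big(\RHom(L,L')\big)=\varinjlim_n\Hom(L\otimes K_n,L'[i]).
\]
Since $L\otimes K_n\in\D_\p^{\le0}$, this vanishes for $i\le1$. Now use the long exact sequence of local cohomology.
\end{proof}

\subsection{Modification along the singular curves}
Let $\sigma$ be rational, and let $\phi$ be a rational cut with $\phi<\phi_\delta(\sigma)<\phi+1$. Equip $\T$ and all $\D_\p$ with the t-structures induced by $\hP(\phi,\phi+1]$.

\begin{proposition}\label{pp:curves}
There is an object $T\in\T$, together with an isomorphism $T\cong\Lambda$ over $V$, such that the following hold.
\begin{enumerate}
\item $T_\p$ is adapted for every prime $\p$ of height $2$.
\item $\Hom(T,\hP(\le\phi))=0$.
\item For every $\psi>\phi+1$, there is a morphism $T\to T^+$ with cone in $\D$ such that $\Hom(T^+,\hP(\ge\psi))=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $L^-\to\Lambda$, invertible over $V$, with $L^-\in\T^{\le0}$. By Proposition~\ref{pp:point}, the number $-\phi-1$ is a lower bound for $\sigma^\vee$. Dualizing and using \eqref{eq:dual}, we obtain $\Lambda\to L^+$, invertible over $V$, with $\Hom(L^+,\hP(\ge\phi+1))=0$. Lemma~\ref{lem:nak} gives $\Hom(L^+,\T^{\le-1})=0$. Localizing, we find $\Hom(L^+_\p,\D_\p^{\le-1})=0$ for all $\p$.

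Let $C$ be the cone of $L^-\to L^+$, and let $T$ be the fibre of $L^+\to\tau_{\ge1}C$. The object $C$ vanishes over $V$, so $C_\p\in\D_\p$ in height $2$. Lemma~\ref{lem:adapted} now gives $1^\circ$. The triangle $L^-\to T\to\tau_{\le0}C$ gives $2^\circ$.

For $3^\circ$, we may decrease $\psi$ and assume that it is a rational cut. Over $\Lambda^{\op}$, consider the extended t-structure attached to $\hP^\vee(-\psi,-\psi+1]$. It suffices to show that $\tau_{\ge1}(T^*)$ vanishes over $U$, because $T^+=(\tau_{\le0}(T^*))^*$ then works.

Suppose not, and let $i\ge1$ be maximal such that $G=\h^i(T^*)$ is non-zero over $U$. Since $-\psi$ is a lower bound for $\sigma^\vee$, the object $G$ vanishes over $V$. So its support is a curve. Choose $f\in\m$ outside the generic points of this curve, let $\p$ be one of these points, and put $G'=G_{[f]}[-i]$. Then
\[
    \Hom(T^*,G')_\p\ne0\quad\text{and}\quad G'/f\in\hP^\vee(\le-\psi).
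\]
Put $Y=(G')^\dagger$. By \eqref{eq:dual} and \eqref{eq:dagger}, we have $\Hom(T_\p,Y_\p)\ne0$ and $Y/f\in\hP(\ge\psi)\subset\D^{\le-1}$. Lemma~\ref{lem:nak} shows first that $Y\in\T^{\le-1}$. As $T_\p$ is adapted, it then shows that $\Hom(T_\p,Y_\p)=0$. This is a contradiction.
\end{proof}

\subsection{Modification at the closed point}
We can now prove the main theorem.

\begin{theorem}\label{thm:normal}
Let $\sigma=(Z,\hP)\in\Stab\D$ and $|c-\phi_\delta(\sigma)|<1$. There is an $R$-linear auto-equivalence $\Phi$ of $\T$, preserving $\D$, such that
\[
    \Phi(\A)\subset\hP(c-1,c+1].
\]
The same statement holds for the interval $[c-1,c+1)$.
\end{theorem}
\begin{proof}
Let $\h$ be $\hP(c-1,c]$ in the first case, and $\hP[c-1,c)$ in the second. Choose a rational cut $\phi$ and a number $\psi$ with
\[
    c-1<\phi<\phi_\delta(\sigma)<\phi+1<\psi<c+1 .
\]
Take a rational $\sigma'=(Z',\hP')$ so close to $\sigma$ that
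\[
    \phi<\phi_\delta(\sigma')<\phi+1,\qquad \hP(\le c-1)\subset\hP'(\le\phi),\qquad \hP(\ge c+1)\subset\hP'(\ge\psi).
\]
Proposition~\ref{pp:curves}, applied to $\sigma'$, gives a morphism $T\to T^+$. It satisfies the hypotheses of Lemma~\ref{lem:adapted} for $\p=\m$ and the heart $\h$. We obtain an adapted object $L$, isomorphic to $T$ over $U$.

\emph{Step 1: the endomorphisms of $L$.} Let $(T',L')$ be a second pair with the same properties, possibly equal to $(T,L)$. Over $V$, the complex $\RHom(T,T')$ is identified with $\Lambda$. Let $\p$ have height $2$. By Lemma~\ref{lem:adapted}, the complex $\RHom(T,T')_\p$ is concentrated in degree $0$, where it equals $H^0(U_\p,\Lambda)=\Lambda_\p$. So the identification extends to
\[
    \RHom(L,L')|_U\cong\RHom(T,T')|_U\cong\Lambda|_U .
\]
As $\Lambda$ has depth $3$, we have $H^0(U,\Lambda)=\Lambda$ and $H^1(U,\Lambda)=0$. Lemma~\ref{lem:adapted}, now with $d=3$, gives
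\begin{equation}\label{eq:tilting}
    \Hom(L,L')=\Lambda,\qquad\Hom(L,L'[i])=0\quad(i\ne0).
\end{equation}
The first identification is restriction to the generic point, so it respects composition.

\emph{Step 2: $L$ generates $\T$.} By \eqref{eq:tilting}, the dg endomorphism algebra of $L$ is quasi-isomorphic to $\Lambda$. So there is a fully faithful $R$-linear functor $\Phi\colon\T\to\T$ with $\Phi(\Lambda)=L$, see \cite{Ke}. Its right adjoint $\RHom(L,-)$ takes values in $\T$. Both functors preserve $\D$, by $R$-linearity.

Thus $\D$ has a semi-orthogonal decomposition into $\Phi(\D)$ and $\D\cap L^\perp$. By \eqref{eq:dual}, this decomposition is orthogonal. Each simple module lies in one of the two parts. If both parts contained a simple, the algebras $\Lambda/\m^n\Lambda$ would split compatibly as products, and so would the prime ring $\Lambda$. Hence $\D\cap L^\perp=0$. If $X\in L^\perp$, then $X\otimes K_1\in\D\cap L^\perp$, and so $X=0$. Therefore $\Phi$ is an equivalence.

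\emph{Step 3: the phases.} Since $L$ is adapted, $\Hom(L,\h[j])=0$ for $j\ne0,1$. This says that $\Phi^{-1}(\h)\subset\A*\A[-1]$. Equivalently, $\Phi(\A)\subset\h[1]*\h$, which is the assertion.
\end{proof}

\subsection{Semistable objects}
Every phase is congruent modulo $1$ to a point of the interval $J=[\phi_\delta-\frac12,\phi_\delta+\frac12]$.

\begin{theorem}\label{thm:king}
Let $\sigma=(Z,\hP)\in\Stab\D$. There are a finite set $B\subset J$ and a family of auto-equivalences $(\Phi_\psi)_{\psi\in J}$, constant on each component of $J\setminus B$, with the following properties. Put $\theta_\psi=\Im(e^{-\mathrm{i}\pi\psi}Z\circ\Phi_\psi)$.
\begin{enumerate}
\item If $\psi\notin B$, then $\hP(\psi)=\Phi_\psi(\W_{\theta_\psi})$.
\item If $\psi\in B$, then every object of $\hP(\psi)$ is an extension, inside $\hP(\psi)$, of $\Phi_\psi(N')[-1]$ by $\Phi_\psi(N)$, for some $N,N'\in\W_{\theta_\psi}$.
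\item If $\sigma$ is generic, then $\hP(\psi)$ equals $\Phi_\psi(\W_{\theta_\psi})$ up to shift, for every $\psi\in J$.
\end{enumerate}
\end{theorem}
\begin{proof}
For $c\in J$, let $\Phi_c^+$ and $\Phi_c^-$ be given by Theorem~\ref{thm:normal} for $(c-1,c+1]$ and $[c-1,c+1)$ respectively. The images of the simple modules have only finitely many Harder-Narasimhan factors in total. So there is $\epsilon_c>0$ such that
\[
    \Phi_c^\pm(\A)\subset\hP(\psi-1,\psi+1)\quad\text{whenever}\quad 0<\pm(\psi-c)<\epsilon_c .
\]
Cover $J$ by finitely many intervals $(c-\epsilon_c,c+\epsilon_c)$. Let $B$ consist of their centres and of those of their endpoints that lie in $J$. On each component of $J\setminus B$ use a suitable $\Phi_c^\pm$, and for $\psi\in B$ use $\Phi_\psi^+$. Now apply Lemma~\ref{lem:king} to $\Phi_\psi^{-1}(\sigma)$.
\end{proof}

Write $\len(E)$ for the total length of the cohomology of $E$, and $m_\sigma(E)$ for its mass.

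\begin{corollary}\label{cor:moduli}
Let $\sigma\in\Stab\D$.
\begin{enumerate}
\item There is a constant $C$ with $\len(E)\le C\,m_\sigma(E)$ for all $E\in\D$.
\item Suppose that $R$ is an algebra over its residue field, that this field is algebraically closed, and that $\sigma$ is generic. Then the S-equivalence classes of semistable objects of any given class and phase are the closed points of one of King's projective moduli spaces of $\Lambda/\m\Lambda$-modules.
\end{enumerate}
\end{corollary}
\begin{proof}
Length is subadditive in triangles, so for $1^\circ$ we may take $E\in\hP(\psi)$ with $\psi\in J$. By Theorem~\ref{thm:king}, we may further assume that $E$ is a shift of $\Phi_\psi(N)$ for a module $N$. The length of $N$ is linear in its class, so the support property bounds it by a multiple of $|Z(E)|$. Each of the finitely many $\Phi_\psi$ multiplies lengths by at most a constant. This proves $1^\circ$.

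A stable module has no non-zero nilpotent endomorphism, so it is killed by $\m$. Hence $2^\circ$ follows from Theorem~\ref{thm:king} and \cite[Section 4]{Ki}.
\end{proof}

\section{$F$-stability}
In this section, $F$ is a ring automorphism of $\Lambda$. The main example is a Frobenius morphism over $\overline{\mathbb{F}}_q$, twisted by a quiver automorphism as in \cite{DD,CQ}. It acts on the centre $R$ and preserves $V$. We also write $F$ for the induced auto-equivalence of $\T$. It fixes the object $\Lambda$ and acts on $\End(\Lambda)=\Lambda$ by $F$. A stability condition is \emph{$F$-stable} if it is fixed by this functor.

\begin{theorem}\label{thm:F}
\leavevmode
\begin{enumerate}
\item If $\A\subset\hP(c-1,c+1)$ for some $c$, then $\sigma$ is $F$-stable if and only if $Z\circ F=Z$.
\item If $\sigma$ is $F$-stable, then $\Phi$ in Theorem~\ref{thm:normal} can be chosen so that $\Phi\circ F\cong F\circ\Phi$ on $\A$. For this choice, $\Phi^{-1}(\sigma)$ is $F$-stable.
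\end{enumerate}
In particular, for $F$-stable $\sigma$, the parameters $\theta_\psi$ in Theorem~\ref{thm:king} can be taken $F$-invariant, and the equivalences there commute with $F$.
\end{theorem}
\begin{proof}
Since $F(\A)=\A$, the hypothesis of $1^\circ$ holds for $F(\sigma)$ too. So $1^\circ$ follows from Lemma~\ref{lem:king}.

For $2^\circ$, note that the $F$-invariant central charges form a subspace defined over $\mathbb{Q}$. A small deformation of $\sigma$ within this subspace is $F$-stable, because $\sigma\mapsto Z$ is locally injective. So we may take $\sigma'$ to be $F$-stable in the proof of Theorem~\ref{thm:normal}. Then $(FT,FL)$ has the same properties as $(T,L)$.

By \eqref{eq:tilting}, the element $1\in\Lambda$ defines an isomorphism $L\cong FL$. Under it, $F$ acts on $\End(L)=\Lambda$ by the given automorphism, as one checks at the generic point. Hence the heart $\Phi(\A)$ is $F$-stable, and the equivalence $\Hom(L,-)\colon\Phi(\A)\to\A$ commutes with $F$. Thus $Z\circ\Phi$ is $F$-invariant. Finally, $\Phi^{-1}(\sigma)$ satisfies the hypothesis of $1^\circ$ after a small change of $c$.
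\end{proof}

\begin{remark}
For a Frobenius morphism, finite dimensional modules equipped with an isomorphism to their twist are modules over the folded algebra $\Lambda^F$, see \cite{DD}. So, at the phases where Theorem~\ref{thm:king} gives an equivalence, folding an $F$-stable condition produces King semistable $\Lambda^F$-modules.
\end{remark}

\section{Numerical and Gepner type stability conditions}
In this section, we draw two consequences from $Z(\delta)\ne0$. Fix $\q\in V$ of height $2$ and $f\in\m\setminus\q$, and put $Y=\Lambda/\q\Lambda$. By \eqref{eq:delta}, the class $[Y/f]$ is a positive multiple of $\delta$.

As in \cite{CQ}, a stability condition is \emph{numerical} if $Z$ vanishes on the radical of the Euler form of $\D$ itself.

\begin{theorem}\label{thm:numerical}
No component of $\Stab\D$ contains a numerical stability condition.
\end{theorem}
\begin{proof}
For $E\in\D$, the complex $\RHom(Y,E)$ has finite length cohomology. So $\chi(Y/f,E)=0$, and $\delta$ lies in the radical. But $Z(\delta)\ne0$ by Proposition~\ref{pp:point}.
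\end{proof}

The element $s\in\mathbb{C}$ acts on $\Stab\D$, multiplying central charges by $e^{-\mathrm{i}\pi s}$. A stability condition has \emph{Gepner type $(\Psi,s)$} if $\Psi(\sigma)=s\cdot\sigma$. We consider auto-equivalences $\Psi$ of $\T$ that are semilinear over an automorphism of $R$. These include all those given by two-sided tilting complexes, and all Frobenius functors.

\begin{theorem}\label{thm:Gepner}
If $\sigma$ has Gepner type $(\Psi,s)$, then $s\in\mathbb{Z}$. Thus $\sigma$ is fixed by $\Psi\circ[-s]$.
\end{theorem}
\begin{proof}
Let $\q'$ and $f'$ be the images of $\q$ and $f$ under the automorphism of $R$. Then $\q'\in V$, the object $\Psi(Y)$ is supported on the closure of $\q'$, and $\Psi(Y/f)\cong\Psi(Y)/f'$. By \eqref{eq:delta}, the lattice automorphism $\Psi$ of $K(\D)$ preserves the line $\mathbb{Q}\delta$. Hence $\Psi(\delta)=\pm\delta$. Evaluating the Gepner equation on $\delta$ gives $e^{-\mathrm{i}\pi s}Z(\delta)=\pm Z(\delta)$. Since $Z(\delta)\ne0$, the number $s$ is an integer.
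\end{proof}

\end{document}
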